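# Birational geometry of every smooth Fano hypersurface of index two in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+1}$ be any smooth complex hypersurface of degree $n\ge75$. We prove that every birational self-map of $X$ is regular, and that the only fibrations of $X$ into uniruled varieties are the pencils of hyperplane sections. In particular, $X$ is not rational. We also determine all Mori fibre spaces birational to $X$, up to isomorphism of generic fibres. No generality assumption is made.

## 1. Introduction

The method of maximal singularities, used for example in Grinenko's study of a nodal double quadric [G], aims to find all birational self-maps and all Mori fibre structures of a given Fano variety. The basic test case is a smooth hypersurface $X_d\subset\mathbb P^{n+1}$, which has index $n+2-d$. The best previous results are the following.

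* **Index one.** Every smooth $X_{n+1}$ with $n\ge3$ is birationally superrigid. This goes back to Iskovskikh and Manin [IM] and was completed by de Fernex [dF]. Zhuang [Z] extended it to complete intersections of large dimension.
* **Index two, general members.** For $n\ge14$, Pukhlikov [P3] described the rationally connected fibrations and the birational self-maps of a *Zariski general* $X_n$. His proof needs regularity conditions at every point. These fail, for instance, for the Fermat hypersurface.
* **Very general members.** Degeneration methods, starting with Kollár [Ko], prove non-rationality of *very general* hypersurfaces. They now reach all degrees $d\ge4$; see [BBPZ] and the account in [F].
* **All smooth members of index at least two.** As far as I know, non-rationality of every smooth member was known only in small dimension. Examples are cubic threefolds [CG] and, through quantum cohomology, quartic fourfolds [Q]. The question of when every smooth member is non-rational is raised in [CCKKM, §1].

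We settle index two in large dimension. For a linear subspace $\Lambda\subset\mathbb P^{n+1}$ of codimension two, let $Y_\Lambda$ be the blow-up of $X$ along $X\cap\Lambda$. Projection from $\Lambda$ gives a morphism $Y_\Lambda\to\mathbb P^1$.

**Main Theorem.** *Let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be any smooth hypersurface of degree $n\ge75$.*

1. *Let $\varphi:X\dashrightarrow S$ be a dominant rational map with $0<\dim S<n$. Suppose its general fibre is irreducible and has Kodaira dimension $-\infty$ (for example, it is uniruled). Then, up to a birational change of $S$, the map $\varphi$ is the projection from some $\Lambda$.*
2. *Each $Y_\Lambda\to\mathbb P^1$ is a Mori fibre space. Conversely, let $\chi:X\dashrightarrow V$ be birational, where $V\to S$ is a Mori fibre space. Then either $S$ is a point and $\chi$ is an isomorphism, or $S\cong\mathbb P^1$ and $\chi$ induces an isomorphism between the generic fibres of some $Y_\Lambda\to\mathbb P^1$ and of $V\to S$.*
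3. *The group $\operatorname{Bir}(X)$ equals $\operatorname{Aut}(X)$. The variety $X$ is not rational, and is not birational to a conic bundle.*

Smaller dimensions and indices at least three are not treated here.

**Method.** Zhuang excludes maximal singularities by comparing two estimates for the colength of a multiplier ideal. This requires a small non-klt locus, which the classical multiplicity bounds provide in index one but not in index two. We obtain it from a genus bound for subvarieties of large dimension in any smooth hypersurface (Proposition 4.1), together with the Demailly–Pham inequality.

There is a second difficulty: for special $X$, maximal singularities do occur in fibres of $Y_\Lambda\to\mathbb P^1$ (Remark 6.4). We bound their total contribution by a relative form of Zhuang's argument that allows non-effective boundaries (Lemma 6.3).

## 2. Conventions and quoted results

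We write $H$ for the hyperplane class and $A(G)$ for the log discrepancy of a prime divisor $G$ over a variety.

A *mobile boundary* is $M=c\mathcal M$, where $c\in\mathbb Q_{>0}$ and $\mathcal M$ is a linear system without fixed components. The number $\operatorname{ord}_GM$ is $c$ times the order along $G$ of the base ideal. We put $M^2=c^2D_1\cdot D_2$ for general $D_1,D_2\in\mathcal M$. A pair $(V,M)$ is canonical if $\operatorname{ord}_GM\le A(G)-1$ for all exceptional $G$.

We freely use Nadel vanishing, inversion of adjunction and semicontinuity of log canonical thresholds; see [L, Ch. 9]. We also use that an effective boundary of multiplicity at most $1$ at a smooth point is canonical near that point. The other inputs are as follows.

**(A) Gauss map.** The Gauss map of a smooth hypersurface of degree at least two is finite. Hence its hyperplane sections have isolated singularities, and its linear sections of codimension two are singular in dimension at most one.

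**(B) Multiplicity bound** [P2, Proposition 5]. Let $V$ be a smooth hypersurface of degree $d$ and dimension greater than $4$. Let $\Theta$ be an effective $\mathbb Q$-cycle on $V$ of codimension $i\in\{1,2\}$. Then
$$\dim\{x:\operatorname{mult}_x\Theta>\deg\Theta/d\}\le i-1 .$$
If $V$ has isolated singularities instead, a general hyperplane section shows that this dimension is at most $i$.

**(C) Mixed multiplicities.** Let $\mathfrak c$ be an $\mathfrak m$-primary ideal at a smooth point of a $k$-fold. Let $e_i$ be its multiplicity on a general smooth $i$-dimensional germ, with $e_0=1$. Then
$$\operatorname{lct}(\mathfrak c)\ge\sum_{i=0}^{k-1}\frac{e_i}{e_{i+1}},\qquad e_k\le k!\,\dim_{\mathbb C}\mathcal O/\mathfrak c .$$
The first inequality is due to Demailly and Pham [DP], and the second to Lech [Le].

**(D) Subadjunction** ([Ka]; in this generality, [FH, Theorem 1.2]). Let $V$ be smooth and projective, and let $\Delta$ be an effective $\mathbb Q$-divisor. Let the curve $W$ be an lc centre of $(V,\Delta)$, where the pair need only be lc at the generic point of $W$. If $g$ is the geometric genus of $W$, then $2g-2\le(K_V+\Delta)\cdot W$.

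**(E) Noether–Fano** [C, Theorem 4.2]. Let $\chi:V_1\dashrightarrow V_2$ be a birational map of $\mathbb Q$-factorial terminal Fano varieties of Picard rank one, over a field of characteristic zero. Let $M\sim_{\mathbb Q}-K_{V_1}$ be a multiple of the transform of a very ample system on $V_2$. If $(V_1,M)$ is canonical, then $\chi$ is an isomorphism.

## 3. Two local lemmas

The first lemma follows from Pukhlikov's technique of counting multiplicities, which also gives inequality (9) of [G].

**Lemma 3.1.** *Let $V$ be smooth, $M$ a mobile boundary, $F$ an effective divisor, and $G$ an exceptional divisor over $V$ with centre $B$. Suppose $M^2=\Theta'+\Theta''$, where both cycles are effective and*
$$\operatorname{mult}_B\Theta'\le1,\qquad \operatorname{Supp}\Theta''\subset F,\qquad \operatorname{mult}_B\Theta''\le N .$$
*Then $2\operatorname{ord}_GM-N\operatorname{ord}_GF\le A(G)$. If $\operatorname{codim}B\ge3$, the right side can be replaced by $A(G)-1$.*

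*Proof.* Suppose first that $\operatorname{codim}B\ge3$. Blow up the successive centres $B_0=B,\dots,B_{K-1}$ of $G$, working near their generic points, until $G$ appears. Let $B_0,\dots,B_{L-1}$ be the centres of codimension at least three. Let $p_i$ be the order along $G$ of the $i$-th exceptional divisor, and put $\Sigma_0=\sum_{i\le L}p_i$ and $\Sigma_1=\sum_{i>L}p_i$.

Let $\nu_i$ and $m_i$ be the multiplicities along $B_{i-1}$ of the strict transforms of $M$ and $M^2$. Then
$$\operatorname{ord}_GM=\sum_{i\le K} p_i\nu_i,\qquad A(G)-1\ge2\Sigma_0+\Sigma_1,\qquad \sum_{i\le K}p_i\nu_i^2\le\sum_{i\le L}p_im_i .$$
The last inequality is [P1, Theorem 7.1].

The cycle $\Theta'$ contributes at most $1$ to each $m_i$. The cycle $\Theta''$ contributes at most $N$, and contributes only when $B_{i-1}$ lies on the strict transform of $F$. Thus $\sum_{i\le L}p_im_i\le\Sigma_0+N\operatorname{ord}_GF$. By Cauchy–Schwarz,
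$$2\operatorname{ord}_GM\le2\sqrt{(\Sigma_0+\Sigma_1)(\Sigma_0+N\operatorname{ord}_GF)}\le2\Sigma_0+\Sigma_1+N\operatorname{ord}_GF .$$

If $\operatorname{codim}B=2$, apply this on $V\times\mathbb A^1$ to the blow-up of $G\times\{0\}$. That divisor has log discrepancy $A(G)+1$, and its centre has codimension three. ∎

Say that a normal variety satisfies $(*)$ if each of its singular points is a hypersurface double point whose quadratic part has rank at least two. The next lemma is a variant of Zhuang's colength estimate [Z].

**Lemma 3.2.** *Let $V$ satisfy $(*)$, let $q=\dim V-2\ge1$, and let $p\ge1$ be an integer. Let $\mathfrak b\subset\mathcal O_{V,P}$ be an $\mathfrak m_P$-primary ideal such that $(V,\mathfrak b^{q/p})$ is not lc at $P$. Then for every $\tau\in\mathfrak m_P$,*
$$\dim_{\mathbb C}\mathcal O_{V,P}/(\mathfrak b,\tau)\ \ge\ \frac1q\binom{q+p}{p}.$$

*Proof.* Write $V=\{g=0\}$ in a smooth germ $T$ of dimension $q+3$, and let $\tilde{\mathfrak b}\subset\mathcal O_T$ be the preimage of $\mathfrak b$. By adjunction, $(T,\,g\cdot\tilde{\mathfrak b}^{q/p})$ is not lc.

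On the finite-dimensional algebra $\mathcal O_T/\tilde{\mathfrak b}$, multiplication by an element of the maximal ideal has largest rank when the element is general. So we may assume that $\tau$ is general. Let $T'=\{\tau=0\}$, and let $g'$ and $\mathfrak b'$ be the restrictions to $T'$. By inversion of adjunction, $(T',g'\cdot\mathfrak b'^{\,q/p})$ is not lc. We must bound the colength of $\mathfrak b'$.

By $(*)$, there are coordinates $u,v,z_1,\dots,z_q$ on $T'$ in which the lowest-order part of $g'$ is $u$ or $uv+Q(z)$. Give the variables generic weights close to $1$, with those of $u,v$ slightly smaller than the others, and degenerate to initial terms. Then $g'$ becomes $g_0=u$ or $g_0=uv$, and $\mathfrak b'$ becomes a monomial ideal $\mathfrak b_0$ of the same colength.

By semicontinuity, the monomial pair $g_0\cdot\mathfrak b_0^{q/p}$ is not lc. So some monomial valuation $\omega$ satisfies
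$$\omega(g_0)+\tfrac qp\,\omega(\mathfrak b_0)>\omega(u)+\omega(v)+\sum_i\omega(z_i).$$
Hence $\omega(\mathfrak b_0)>\frac pq\sum_i\omega(z_i)$.

Cyclic permutation of the $z_i$ acts on the $\binom{q+p}p$ monomials in $z$ of degree at most $p$. On each orbit the average of $\omega$ is at most $\frac pq\sum_i\omega(z_i)$. So each orbit contains a monomial outside $\mathfrak b_0$. Orbits have at most $q$ elements, and the bound follows. ∎

## 4. Subvarieties of large dimension

In this section $X\subset\mathbb P^{n+1}$ is a smooth hypersurface of any degree $d\ge3$, and $n\ge5$.

**Proposition 4.1.** *Let $W\subsetneq X$ be an irreducible subvariety of dimension $w>n/2$. The geometric genus $g$ of a general linear curve section of $W$ satisfies*
$$2g-2\ge(d-3)\deg W .$$

*Proof.* Put $c=n-w$, so that $w\ge c+1$. Choose a resolution $\widetilde W\to W$ on which the affine tangent spaces of $W$ extend to a subbundle $\mathcal S\subset\mathcal O^{n+2}$ of rank $w+1$. The quotient $\mathcal Q$ has rank $c+1$.

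Put $L=(d-1)H$. The gradient of the equation of $X$ vanishes nowhere and annihilates $\mathcal S$, so it gives a surjection $\mathcal Q\to\mathcal O(L)$. Therefore $c_{c+1}(\mathcal Q(-L))=0$. Intersecting with $L^{w-c-1}$ gives
$$\sum_{i=0}^{c+1}(-1)^ix_i=0,\qquad\text{where } x_i=c_i(\mathcal Q)\cdot L^{w-i}. \tag{1}$$

On the bundle of lines in $\mathcal S$, the tautological class $\zeta=\mathcal O(1)$ is nef, and $x_i=\zeta^{w+i}\cdot L^{w-i}$. By the Khovanskii–Teissier inequalities [L, §1.6], the sequence $(x_i)$ is non-negative and log-concave, with no internal zeros. If $x_1<x_0$, it is non-increasing, and the sum in (1) is at least $x_0-x_1>0$. Hence $x_1\ge x_0$, that is,
$$c_1(\mathcal Q)\cdot H^{w-1}\ge(d-1)\deg W. \tag{2}$$

Let $\Pi\subset\mathbb C^{n+2}$ be a general subspace of codimension $w-1$, and let $C\subset\widetilde W$ be the preimage of $\mathbb P(\Pi)$. It is a smooth curve of genus $g$. The map
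$$\mathcal S|_C\to(\mathbb C^{n+2}/\Pi)\otimes\mathcal O_C$$
is surjective. Indeed, for a fixed point of $\widetilde W$, lying on $C$ imposes $w-1$ conditions on $\Pi$, and failure of surjectivity imposes two more. The total exceeds $\dim\widetilde W$.

The kernel $\mathcal S'$ is the rank two bundle of affine tangent spaces of the curve. Differentiation gives a nonzero map $T_C(-H)\to\mathcal S'/\mathcal O_C(-H)$. Hence
$$\deg\mathcal Q|_C=-\deg\mathcal S'\le2g-2+2\deg W .$$
Together with (2), this proves the claim. ∎

**Corollary 4.2.** *Let $\Delta\sim_{\mathbb Q}sH$ be effective on $X$, and let $W$ be an lc centre of $(X,\Delta)$ with $\dim W>n/2$. Then $\operatorname{codim}_XW\le s$.*

*Proof.* Put $c=\operatorname{codim}_XW$, and cut by general hyperplanes until $W$ becomes a curve. The resulting section of $X$ has canonical class $(d-c-3)H$. By Proposition 4.1 and (D),
$$(d-3)\deg W\le2g-2\le(d-c-3+s)\deg W .\qquad∎$$

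The next statement corresponds to [P3, Theorem 4], and the idea of using cones of secant lines comes from there. We give a proof that uses only the smoothness of $X$.

**Proposition 4.3.** *Let $\mathcal M\subset|mH|$ be mobile, and let $Z\subset X$ be irreducible of codimension two with $\mu=\operatorname{mult}_Z\mathcal M>m/2$. Then $Z=X\cap\Lambda$ for a linear subspace $\Lambda$ of codimension two.*

*Proof.* By (A), each $X\cap\Lambda$ is normal, and hence irreducible. So it suffices to find $\Lambda\supset Z$. Suppose there is none, and let $B$ be the base locus of $\mathcal M$.

*A general secant line $\langle z_1,z_2\rangle$ of $Z$ is transversal to $X$ at $z_1$ and $z_2$.* Otherwise the tangent hyperplane to $X$ at every point of $Z$ contains $Z$. At most one hyperplane contains $Z$, so this contradicts (A).

*A general secant meets $B$ only in $z_1$ and $z_2$.* Suppose not, and pass to the affine cones $\hat Z$ and $\hat B$. On an analytic open subset of $\hat Z\times\hat Z$ there are nowhere vanishing holomorphic functions $\alpha,\beta$ with $y=\alpha z_1+\beta z_2\in\hat B$. The image of the differential of $(\lambda,z_1,z_2)\mapsto\lambda y$ has dimension at most $n-1$ and contains $y$. Together with $z_1$, it spans a space containing $T_{z_1}\hat Z+T_{z_2}\hat Z$. By Terracini's lemma, the secant variety of $Z$ has dimension at most $n-1=\dim Z+1$. Such a secant variety is linear [R, Ch. 1], contrary to our assumption.

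Choose a general pair $(z_1,z_2)$ and a point $o\in\langle z_1,z_2\rangle\setminus X$. Projection from $o$ gives a finite map $Z\to\mathbb P^n$. Every component of $Z\times_{\mathbb P^n}Z$ has dimension at least $n-4\ge1$. Let $C$ be the normalization of an irreducible curve in it through $(z_1,z_2)$.

The corresponding lines through $o$ form a $\mathbb P^1$-bundle $\Sigma\to C$ with a map $\sigma:\Sigma\to\mathbb P^{n+1}$. Put $h=\sigma^*H$; then $h^2>0$. The two maps $C\to Z$ give distinct sections $\Gamma_1,\Gamma_2$. They are disjoint from the section contracted to $o$, so $\Gamma_1\equiv\Gamma_2\equiv h$.

By the first claim and $d\ge3$, the divisor $\sigma^*X$ has a further horizontal component $R$. It is also disjoint from the contracted section, so it is numerically a positive multiple of $h$. By the second claim $\sigma(R)\not\subset B$, so some $D\in\mathcal M$ does not contain $\sigma(R)$.

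Near a point of $\sigma(R)$, choose a local equation $\phi$ of $D$ and a local holomorphic retraction $r$ of $\mathbb P^{n+1}$ onto $X$. The function $\phi\circ r\circ\sigma$ vanishes to order at least $\mu$ along $\Gamma_1$ and $\Gamma_2$, and it agrees with $\phi\circ\sigma$ on $R$. Summing local intersection numbers on $R$ gives
$$m\,(h\cdot R)\ \ge\ \mu\,(\Gamma_1+\Gamma_2)\cdot R=2\mu\,(h\cdot R).$$
This contradicts $\mu>m/2$. ∎

## 5. Maximal singularities on $X$

From now on $X$ is smooth of degree $n\ge75$, so $-K_X=2H$.

**Theorem 5.1.** *Let $M=\frac2m\mathcal M$, where $\mathcal M\subset|mH|$ is mobile. If $\operatorname{mult}_ZM\le1$ for every subvariety $Z$ of codimension two, then $(X,M)$ is canonical.*

*Proof.* By (B),
$$\dim\{x:\operatorname{mult}_xM^2>4\}\le1. \tag{3}$$

We shall use the following observation twice. Suppose $\lambda<3/2$ and $\dim\operatorname{Nklt}(X,\lambda M)\le j$. Let $V$ be a general linear section of codimension $j$ through a given point $x\in X$. Then $V$ is smooth, $K_V=(j-2)H$, and the multiplier ideal $\mathfrak b=\mathcal J(V,\lambda M|_V)$ has finite cosupport. Nadel vanishing gives $H^1(V,\mathfrak b(j+1))=0$, and therefore
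$$\dim_{\mathbb C}\mathcal O_{V,x}/\mathfrak b\le h^0(\mathcal O_V(j+1))\le\binom{n+2}{j+1}. \tag{4}$$
Inversion of adjunction gives $\operatorname{lct}_x(V,M|_V)\le\operatorname{lct}_x(X,M)$. By the definition of $\mathfrak b$, every divisor $G$ over $V$ satisfies
$$\operatorname{ord}_G\mathfrak b>\lambda\operatorname{ord}_G(M|_V)-A(G). \tag{5}$$

**Step 1: $\dim\operatorname{Nklt}(X,\lambda M)\le n/2$ for all $\lambda<5/4$.**

Suppose not. On a log resolution, minimize $A(G)/\operatorname{ord}_GM$ over the divisors whose centres have dimension greater than $n/2$. Let $\lambda<5/4$ be the minimum, attained by a divisor with centre $W$. Then $W$ is an lc centre of $(X,\lambda M)$, and $\operatorname{codim}W\ge2$.

Represent $M$ by an average of many general members. Corollary 4.2 gives $\operatorname{codim}W\le2\lambda<3$, so $W$ has codimension two. On a general surface germ transversal to $W$, the mixed multiplicities of $M$ satisfy $e_1\le1$ by hypothesis, and $e_2\le4$ by (3). Now (C) gives $\lambda\ge1/e_1+e_1/4\ge5/4$, a contradiction.

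**Step 2: $\dim\operatorname{Nklt}(X,\lambda_0M)\le1$ for $\lambda_0=15/14$.**

By (3), it suffices to exclude a point $x$ with $\operatorname{mult}_xM^2\le4$ and $\operatorname{lct}_x(X,M)\le\lambda_0$. Take a rational $\lambda\in(\lambda_0,5/4)$, and apply the observation with $j=\lfloor n/2\rfloor$. Then $k=\dim V=\lceil n/2\rceil\ge38$. By (4), the colength $\ell$ of $\mathfrak b$ at $x$ satisfies $\ell\le2^{n+2}\le4^{k+1}$.

There is a divisor $G$ over $V$ whose centre contains $x$ and which satisfies $A(G)\le\lambda_0\operatorname{ord}_G(M|_V)$. Put $\gamma=1/(\lambda-\lambda_0)$. By (5),
$$\gamma\operatorname{ord}_G\mathfrak b\ge\operatorname{ord}_G(M|_V)>0 .$$
In particular $\mathfrak b$ is $\mathfrak m_x$-primary at $x$.

Let $\mathfrak a$ be the base ideal of $\mathcal M|_V$. For a sufficiently divisible integer $s$, put
$$\mathfrak c=\mathfrak a^{2s/m}+\mathfrak b^{s\gamma},\qquad \bar e_i=e_i(\mathfrak c)/s^i .$$
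The divisor $G$ shows that $s\operatorname{lct}(\mathfrak c)\le\lambda_0$. The first summand of $\mathfrak c$ gives $\bar e_2\le\operatorname{mult}_xM^2\le4$. The second summand and Lech's inequality give $\bar e_k\le\gamma^kk!\,\ell$.

Put $u=k-2$. By (C) and the inequality of arithmetic and geometric means,
$$\lambda_0\ \ge\ \frac2{\sqrt{\bar e_2}}+u\Big(\frac{\bar e_2}{\bar e_k}\Big)^{1/u}.$$
The first term lies between $1$ and $\lambda_0$. Hence $\bar e_2\ge4/\lambda_0^2$ and $\bar e_k\ge\bar e_2(14u)^u$. Combining the estimates,
$$4^{k+1}\ge(\lambda-\lambda_0)^k\,\frac4{\lambda_0^2}\,\frac{(14u)^u}{k!}.$$
Letting $\lambda\to5/4$ gives
$$4^{k+1}\ge\frac19\Big(\frac52\Big)^u\frac{u^u}{k!}.$$
Since $u!\le \mathrm e^{1-u}u^{u+1/2}$, this implies $(5\mathrm e/8)^{k-2}\le576\,\mathrm e\,k^{5/2}$. At $k=38$ the logarithm of the left side exceeds $19$, while that of the right side is less than $17$. The difference increases with $k$. This is a contradiction.

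**Step 3: $(X,M)$ is canonical.**

Suppose an exceptional divisor $G$ with centre $B$ has $\operatorname{ord}_GM>A(G)-1$. The hypothesis excludes $\operatorname{codim}B=2$. Lemma 3.1, applied to $M/2$ with $N=0$, then gives $\operatorname{mult}_BM^2>4$. By (3), $\dim B\le1$. So $A(G)\ge n-1$, and for $x\in B$,
$$\operatorname{lct}_x(X,M)<\frac{n-1}{n-2}.$$

By Step 2 we may apply the observation with $\lambda=\lambda_0$ and $j=1$. By (5), some divisor $G'$ over $V$, with centre containing $x$, satisfies
$$\frac{\operatorname{ord}_{G'}\mathfrak b}{A(G')}>\frac{15}{14}\cdot\frac{n-2}{n-1}-1\ge\frac4{n-3}.$$
The last inequality holds for $n\ge75$. Lemma 3.2 with $q=n-3$ and $p=4$, together with (4), gives
$$\frac1{n-3}\binom{n+1}4\le\binom{n+2}2 .$$
This is false for $n\ge15$. ∎

## 6. Maximal singularities on a pencil

Fix $\Lambda$. Put $Z=X\cap\Lambda$ and $Y=Y_\Lambda\subset X\times\mathbb P^1$. Let $f:Y\to\mathbb P^1$ be the projection. Its fibres $F_t$ are hyperplane sections of $X$; let $F$ be their class. The exceptional divisor has class $H-F$, so $-K_Y=H+F$.

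For $0\le j\le3$, let $V_j\subset Y$ be the intersection of $j$ general members of the very ample system $|H+F|$.

**Lemma 6.1.** *Each $V_j$ satisfies $(*)$. A divisor $G$ over $Y$ with centre of dimension $j\le3$ has $A(G)\ge n-j-2$. The morphism $f$ is a Mori fibre space.*

*Proof.* Near a point $(x,0)$, the variety $Y$ is given in $X\times\mathbb A^1$ by $l_0-tl_1=0$, where $l_0,l_1$ generate the pencil. The point is singular only if $x\in Z$ and $\{l_0=0\}$ is tangent to $X$ at $x$. In that case $l_1$ is a local coordinate on $X$, and the term $tl_1$ forces the quadratic part to have rank at least two.

By (A), $\dim\operatorname{Sing}Y\le1$. So $Y$ is normal and satisfies $(*)$. At each singular point, a general hyperplane section through that point preserves $(*)$. A dimension count then shows that $V_1$ satisfies $(*)$. The varieties $V_2$ and $V_3$ are smooth.

On a resolution containing $G$, cutting down to $V_j$ gives a divisor over $V_j$ with the same log discrepancy, centred at a point $P$. Apply Lemma 3.2 with $\mathfrak b=\mathfrak m_P$, $p=1$ and $q=n-j-2$. Since $1<(q+1)/q$, the pair $(V_j,\mathfrak m_P^q)$ is lc at $P$. Thus $A(G)\ge q$.

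In particular $Y$ is terminal. It is a local complete intersection that is smooth in codimension three, so it is factorial by Grothendieck's theorem. Its class group is $\mathbb ZH\oplus\mathbb ZF$. Hence $f$ is a Mori fibre space. ∎

Let $M\sim_{\mathbb Q}H+bF$ be a mobile boundary on $Y$. Fix a log resolution $U\to Y$ of its base ideal such that, for every $t$, the exceptional divisors and the total transform of $F_t$ have simple normal crossing support. This is possible because only finitely many fibres need further blow-ups. Let $M_U$ be the strict transform of $M$; its linear system is free.

**Theorem 6.2.** *The pair $(Y,M)$ is canonical over the generic point of $\mathbb P^1$. If $b>1$, then $K_U+M_U-\frac{b-1}3F$ is $\mathbb Q$-linearly equivalent to an effective divisor.*

The main step passes from large centres to small ones with little loss.

**Lemma 6.3.** *Let $c\in\{1,2\}$ and $0\le j\le3$. Let $\Delta=sM+\Gamma$, where $s\in(0,c]$ is rational and $\Gamma$ is a $\mathbb Q$-combination of fibres with coefficients of any sign. Suppose $\operatorname{ord}_G\Delta\le A(G)$ for all prime divisors $G\subset U$ whose centres on $Y$ have dimension greater than $j$. Then every prime divisor $G\subset U$ with centre of dimension $j$ satisfies*
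$$\operatorname{ord}_G\Delta\le\frac{n+c-1}{n-j-2}\,A(G).$$

*Proof.* Put $q=n-j-2$, $l=c+j-1$ and $p=l+2$. Then $q+p=n+c-1$, and the factor in the statement is $1+p/q$.

Suppose $G$ violates the conclusion. Multiply $\Delta$ by a rational number slightly less than $1$. We may then assume that $s<c$ and that the inequalities in the hypothesis are strict.

Let $V=V_j$, and let $\pi:\widetilde V\to V$ be its preimage in $U$. Let $\widetilde\Delta$ be the restriction to $\widetilde V$ of $\sum_{E\subset U}(\operatorname{ord}_E\Delta)E$. Define a fractional ideal and an ideal by
$$\mathcal I=\pi_*\mathcal O_{\widetilde V}\big(\lceil K_{\widetilde V/V}-\widetilde\Delta\rceil\big),\qquad\mathfrak b=\mathcal I\cap\mathcal O_V .$$
By the strict inequalities, $\mathfrak b$ has finite cosupport. A component $G'$ of $G\cap\widetilde V$ maps to a point $P$, and
$$\operatorname{ord}_{G'}\mathfrak b>\operatorname{ord}_G\Delta-A(G)>\tfrac pq\,A(G').$$
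Let $\tau$ be a uniformizer of $R=\mathcal O_{\mathbb P^1,f(P)}$. Lemma 3.2 gives
$$\dim_{\mathbb C}\mathcal O_{V,P}/(\mathfrak b,\tau)\ge\frac1q\binom{n+c-1}{l+2}. \tag{6}$$

For an upper bound, choose a sum of fibres $\Gamma'$ with $\Gamma+\Gamma'\ge0$. Then $\mathcal J=\mathcal I(-\Gamma')\subset\mathcal O_V$ is the multiplier ideal of the effective boundary $(\Delta+\Gamma')|_V$. Multiplication by the equation of $\Gamma'$ gives an injection
$$(\mathcal O_V/\mathfrak b)(-\Gamma')\hookrightarrow\mathcal O_V/\mathcal J .$$

Over $\mathbb P^1$ we have $K_V\equiv(j-1)H$. So $lH-K_V-(\Delta+\Gamma')\equiv(c-s)H$ is $f$-ample. By relative Nadel vanishing, the map
$$f_*\mathcal O_V(lH)\to f_*\big((\mathcal O_V/\mathcal J)(lH)\big)$$
is surjective. The generic fibre of $V$ is a hypersurface in $\mathbb P^{n-j}$. Hence the source is locally free of rank at most
$$\rho=\binom{n-j+l}{l}=\binom{n+c-1}l .$$

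Thus $\mathcal O_{V,P}/\mathfrak b$ is a subquotient of $R^{\oplus\rho}$. Since $R$ is a discrete valuation ring, this module has at most $\rho$ generators. So the left side of (6) is at most $\rho$. But the right side of (6) equals
$$\rho\cdot\frac{(q+1)(q+2)}{q(l+1)(l+2)},$$
which exceeds $\rho$ because $l\le4$ and $q\ge70$. ∎

*Proof of Theorem 6.2.* Write $M^2=\Theta^h+\sum_t\Theta_t$, where the components of $\Theta^h$ dominate $\mathbb P^1$ and $\Theta_t$ lies in $F_t$. The two members defining $M^2$ are chosen general with respect to the finitely many exceptional divisors of $U$.

Put $N_t=(\Theta_t\cdot H^{n-2})/n$. Since $H$ is nef and $M^2\cdot H^{n-2}=n(2b+1)$,
$$\sum_tN_t\le2b+1. \tag{7}$$
Let $G\subset U$ be a prime divisor with centre $B$ on $Y$.

*Large centres, first estimate.* Suppose $\dim B\ge3$. Some fibre $F_s$ meets $B$ in dimension at least two. Let $D\sim_{\mathbb Q}M$ be the corresponding multiple of a member that does not contain $F_s$. Then $D|_{F_s}\sim_{\mathbb Q}H$. By (A) and (B), there is a smooth point $y$ of $F_s$ on $B$ with $\operatorname{mult}_y(D|_{F_s})\le1$.

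Near $y$, the pair $(Y,D)$ is canonical, and $(Y,D+F_s)$ is lc by inversion of adjunction. Therefore, if $\dim B\ge3$,
$$\operatorname{ord}_GM\le A(G)-1,\qquad\operatorname{ord}_G(M+F_t)\le A(G)\ \text{ for all }t. \tag{8}$$

*Large centres, second estimate.* Suppose $\dim B\ge4$. Some fibre $F_s$ meets $B$ in dimension at least three. On $F_s$, the cycle $\Theta^h\cdot F_s$ has codimension two and degree $n$, while $\Theta_s$ has codimension one and degree $nN_s$. By (B), there is a smooth point $y$ of $F_s$ on $B$ with
$$\operatorname{mult}_y\Theta^h\le\operatorname{mult}_y(\Theta^h\cdot F_s)\le1,\qquad\operatorname{mult}_y\Theta_s\le N_s .$$
Apply Lemma 3.1 near the generic point of $B$. It gives, for $\dim B\ge4$,
$$\operatorname{ord}_G\Big(2M-\sum_tN_tF_t\Big)\le A(G). \tag{9}$$
For non-exceptional $G$ this inequality is trivial.

*Small centres.* Starting from (8), apply Lemma 6.3 to $M+F_t$ with $c=1$ and $j=2,1,0$. Starting from (9), apply it to $2M-\sum N_tF_t$ with $c=2$ and $j=3,2,1,0$. After each application, divide the boundary by the factor obtained. For $n\ge75$, the accumulated factors are at most
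$$\frac{75^3}{73\cdot72\cdot71}<1.14\qquad\text{and}\qquad\frac{76^4}{73\cdot72\cdot71\cdot70}<1.28 .$$

Suppose $\dim B\le2$, and put $a=A(G)-1$ and $\nu=\operatorname{ord}_GM$. By Lemma 6.1, $A(G)\ge71$, so $A(G)\le\frac{71}{70}a$. We obtain
$$\nu+\operatorname{ord}_GF_t\le\tfrac65a\ \text{ for all }t,\qquad 2\nu-\sum_tN_t\operatorname{ord}_GF_t\le\tfrac75a. \tag{10}$$
If $B$ dominates $\mathbb P^1$, the second inequality gives $\nu<a$. Together with (8), this proves the first assertion of the theorem.

*Total excess.* For each $t$, let $\varepsilon_t\ge0$ be the least number such that
$$\operatorname{ord}_GM-(A(G)-1)\le\varepsilon_t\operatorname{ord}_GF_t$$
for all prime divisors $G\subset U$ lying over $F_t$. Only finitely many $\varepsilon_t$ are nonzero.

Suppose $\varepsilon_t>0$, with equality attained by $G$, and put $y=\operatorname{ord}_GF_t$. By (8), the centre of $G$ has dimension at most two, so (10) applies, with $\nu>a$. The second inequality of (10) gives $N_ty>\frac35a$. The first then gives
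$$\varepsilon_t=\frac{\nu-a}y\le\frac a{5y}-1<\frac{N_t}3-1 .$$

Now let $b>1$. By (7), either all $\varepsilon_t$ vanish or $\sum_t\varepsilon_t\le\frac{2b+1}3-1$. In both cases $\sum_t\varepsilon_t\le\frac23(b-1)$. Finally,
$$K_U+M_U\sim_{\mathbb Q}(b-1)F+\sum_G\big(A(G)-1-\operatorname{ord}_GM\big)G,$$
and the last sum becomes effective after adding the pull-back of $\sum_t\varepsilon_tF_t$. This proves the second assertion. ∎

**Remark 6.4.** The pair $(Y,M)$ need not be canonical. Suppose a hyperplane section $T$ of $X$ has multiplicity $n$ at a point $P$, as happens on the Fermat hypersurface. Take $\Lambda$ general, let $F_0$ be the fibre through $P$, and let $H'$ be a general hyperplane section. The pencil spanned by $T+nF_\infty$ and $H'+nF_0$ is mobile, has class $H+nF$, and has multiplicity $n>n-1$ at $P$. So maximal singularities in the fibres cannot simply be excluded.

## 7. Proof of the Main Theorem

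Let $\mathcal M\subset|mH|$ be a mobile system on $X$, with $m>0$. Let $W$ be a sufficiently high smooth model of $X$, on which the strict transform $\mathcal M_W$ is free.

Suppose $(X,\frac2m\mathcal M)$ is not canonical. By Theorem 5.1 and Proposition 4.3, there is a $\Lambda$ with $\mu=\operatorname{mult}_{X\cap\Lambda}\mathcal M>m/2$. The strict transform of $\mathcal M$ on $Y_\Lambda$ has class $m'H+\mu F$, where $m'=m-\mu$ satisfies $0\le m'<\mu$. If $m'>0$, Theorem 6.2 applies with $b=\mu/m'>1$. Hence one of the following holds.

* **(a)** The pair $(X,\frac2m\mathcal M)$ is canonical.
* **(b)** The system $\mathcal M$ is pulled back from $\mathbb P^1$ by the projection from some $\Lambda$.
* **(c)** For some $\Lambda$ and some $m'>0$, the divisor $K_W+\frac1{m'}\mathcal M_W$ has Iitaka dimension at least one. It is not big, because its push-forward to $Y_\Lambda$ is a multiple of $F$.

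**Part 1.** Take $S$ projective, and let $\mathcal M$ be the transform of a very ample system on $S$. In cases (a) and (c), some divisor $K_W+s\mathcal M_W$ is $\mathbb Q$-effective. Its restriction to a general fibre of $W\to S$ is the canonical class of that fibre, which contradicts the assumption on the Kodaira dimension.

So (b) holds, and $\mathbb C(S)\subset\mathbb C(\mathbb P^1)$. The field $\mathbb C(S)$ is algebraically closed in $\mathbb C(X)$ and has positive transcendence degree. Hence the two fields are equal.

**Part 2.** Each $Y_\Lambda\to\mathbb P^1$ is a Mori fibre space by Lemma 6.1.

Suppose $S$ is a point, and let $\mathcal M$ be the transform of a very ample system $|-rK_V|$. Since $V$ is terminal, $K_W+\frac1r\mathcal M_W$ is equivalent to an effective $V$-exceptional divisor, so it has Iitaka dimension zero. Since $\mathcal M_W$ is big, the divisor $K_W+s\mathcal M_W$ is big for $s>1/r$. For $s\le1/r$ it has Iitaka dimension at most zero. This excludes (c). Case (b) is impossible because $\mathcal M$ defines a birational map. So (a) holds, and $\chi$ is an isomorphism by (E).

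Suppose $\dim S>0$. By Part 1, $S\cong\mathbb P^1$, and $\chi$ induces a birational map $Y_\Lambda\dashrightarrow V$ over $\mathbb P^1$ for some $\Lambda$. Take the transform on $Y_\Lambda$ of a very ample system on $V$, and scale it to a boundary $M\sim_{\mathbb Q}H+bF$. By Theorem 6.2, this boundary is canonical on the generic fibre. By (E) over the field $\mathbb C(\mathbb P^1)$, the map of generic fibres is an isomorphism.

**Part 3.** Part 2 with $V=X$ gives $\operatorname{Bir}(X)=\operatorname{Aut}(X)$. By Part 1, $X$ has no fibration into rational curves. So it is neither rational nor birational to a conic bundle. ∎
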